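\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\kX}{\mathfrak{X}}
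\newcommand{\kY}{\mathfrak{Y}}
\newcommand{\kZ}{\mathfrak{Z}}
\newcommand{\kV}{\mathfrak{V}}
\newcommand{\ol}{\overline}
\newcommand{\Fn}{F^{\natural}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Crys}{Crys}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\logSH}{logSH}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\uHom}{\underline{Hom}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
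\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\title{Six operations for integral $p$-adic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a six-functor formalism of integral $p$-adic sheaves on varieties over a perfect field of characteristic $p$. The perfect complexes of log crystals with nilpotent residues on any projective normal crossing pair embed in it fully faithfully. The main step is that, modulo $p$, every such crystal is built from the cohomology of families of supersingular abelian varieties. These results do not use resolution of singularities. When the base field admits resolution of singularities, the constructible sheaves are moreover preserved by all six operations, satisfy Verdier duality and have finitely generated cohomology over the Witt vectors.
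\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a perfect field $k$ of characteristic $p>0$, with ring of Witt vectors $W$. For $\ell\neq p$, cohomology with coefficients in $\Z_\ell$ is a small part of the theory of constructible $\Z_\ell$-sheaves. An integral $p$-adic analogue of that theory should attach to each $k$-variety $X$ a $W$-linear category $\cD^c(X)$ with three properties:
\begin{enumerate}[label=(\roman*)]
\item\label{i} The categories $\cD^c(X)$ carry Grothendieck's six operations and Verdier duality.
\item\label{ii} $\cD^c(\Spec k)$ is the category of perfect complexes over $W$, so that all cohomology groups are finitely generated.
\item\label{iii} Crystals serve as local systems. They embed fully faithfully in $\cD^c(X)$ if $X$ is smooth and projective, and suitable log crystals do so if $X$ is the complement of a normal crossing divisor.
\end{enumerate}
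After inverting $p$, and in the presence of Frobenius structures, such a theory is given by Berthelot's arithmetic $\cD$-modules, through the work of Caro and Abe (see \cite{Abe}). Integrally, the results we know of concern constant coefficients. Abe and Crew \cite{AC} showed that a finitely generated theory cannot have finite \'etale descent. Assuming resolution of singularities, Ertl--Shiho--Sprang \cite{ESS} constructed a finitely generated theory with cdh descent, and Merici \cite{Mer} represented it in Voevodsky's category of motives. Annala--Hoyois--Iwasa \cite{AHI} and Park \cite{Park} then proved, without resolution, that log crystalline cohomology does not depend on the projective compactification. In another direction, Kipp \cite{Kipp} constructed a six-functor formalism whose dualizable objects are the perfect $F$-gauges. It represents ordinary syntomic cohomology, which is not finitely generated even for $\A^1$, so it does not aim at \ref{ii}.

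Modules over a motivic ring spectrum always carry the six operations \cite{CDWeil,CD}. The difficulty is \ref{iii}. Such modules are generated by the cohomology of algebraic varieties, whereas a crystal is a differential equation with no visible geometric origin. We show that this difficulty disappears after $p$-adic completion.

A \emph{pair} $\kX=(\ol X,D)$ is a smooth variety with a strict normal crossing divisor, and $X=\ol X-D$ is its \emph{interior}. Let $\Crys(\kX)$ be the $\infty$-category of perfect complexes of log crystals on $\kX$ over $W$. Let $\Crys^{\nil}(\kX)$ be the full subcategory of those with nilpotent residues (Definition \ref{def:nil}). This is no condition if $D$ is empty. For a crystal in vector bundles it says that the residues along $D$ are nilpotent modulo $p$. No Frobenius structure is required. Our first theorem holds over any perfect field.

\begin{thm}\label{thm:main}
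For every $k$-variety $X$ there are $W$-linear symmetric monoidal stable $\infty$-categories $\cD^c(X)\subseteq\cD(X)$ with the following properties.
\begin{enumerate}
\item The categories $\cD(X)$ carry the six operations. These satisfy base change, the projection formula, localization and $\A^1$-invariance, and $f^!\simeq f^*[2d]$ for $f$ smooth of relative dimension $d$. The functors $f^*$, $f_!$ and $\otimes$ preserve $\cD^c$.
\item For every projective pair $\kX$ with interior $X$ there is a fully faithful, exact, symmetric monoidal functor
\[
\Phi\colon\Crys^{\nil}(\kX)\longrightarrow\cD^c(X),
\]
compatible with pullback along arbitrary morphisms of projective pairs. In particular $R\Gamma(X,\Phi\cE)\simeq R\Gamma_{\crys}(\kX/W,\cE)$.
\end{enumerate}
\end{thm}

Thus for a morphism of projective pairs $\kY\to\kX$, the complex $R\Gamma_{\crys}(\kY/W,\cE)$ depends only on $\cE$ and on the map of interiors $Y\to X$. For $\cE=\cO$ this is the independence theorem recalled above.

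Finiteness on arbitrary varieties requires resolution of singularities, as it does for constant coefficients in \cite{ESS,Mer}.

\begin{thm}\label{thm:RS}
Suppose that $k$ admits resolution of singularities in the sense of Notation \ref{nota:RS}.
\begin{enumerate}
\item All six operations preserve $\cD^c$. If $a\colon X\to\Spec k$ is the structure map, then $\DD=\uHom(-,a^!\one)$ is an involutive anti-equivalence of $\cD^c(X)$.
\item The functor $R\Gamma$ is an equivalence $\cD^c(\Spec k)\simeq\Perf(W)$.
\item For every log smooth and saturated (for example, semistable) morphism $f$ of projective pairs, $\Phi\circ Rf_{\crys*}\simeq f_*\circ\Phi$.
\end{enumerate}
In particular \ref{i}, \ref{ii} and \ref{iii} hold.
\end{thm}

For example, let $g\colon Y\to X$ be any morphism, with $Y$ possibly open and singular. Then $H^*(Y,g^*\Phi\cE)$ and $H^*_c(Y,g^*\Phi\cE)$ are finitely generated over $W$. For $\cE=\cO$ and $Y$ smooth and quasi-projective, the first is the cohomology of \cite{ESS,Mer}. A formalized proof of resolution in positive characteristic has recently been announced (see \cite[Remark 2]{PS}). We do not rely on it, and we keep resolution as a hypothesis of Theorem \ref{thm:RS}. It is used nowhere else.

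The geometric heart of the paper is a statement about crystals alone. For $g\colon P\to\ol X$ smooth and projective, let $h(P)=Rg_{\crys*}\cO\in\Crys(\kX)$.

\begin{thm}\label{thm:gen}
Let $\kX$ be a projective pair and let $\cT(\kX)\subseteq\Crys(\kX)$ be the thick subcategory generated by the $h(P)$. A crystal $\cE$ has nilpotent residues if and only if $\cE/p\in\cT(\kX)$. Moreover, it is enough to use for $P$ the abelian schemes with supersingular fibres over $\ol X_{k'}$, with $k'/k$ finite.
\end{thm}

This replaces the fact that a local system of $\Z/\ell$-modules is trivialized by a finite \'etale cover.

We now describe the proofs. Cartier descent reduces Theorem \ref{thm:gen} to a single crystal, the Frobenius pullback of $\cO(1)$ on $\P^n$. This is the Dieudonn\'e crystal of a family $H$ of forms of $\alpha_p$, which is the kernel of an isogeny $B\to A$ of abelian schemes by Moret-Bailly's construction \cite{MB} (see also \cite{RoSch}). It is not clear that $H^1$ is a direct summand of $h(A)$, so we cannot simply take a cone. Instead we use the bar construction of $BH=[A/B]$, guided by Mondal's description of Dieudonn\'e modules as $H^2_{\crys}(BH)$ \cite{Mon}. We arrange that an endomorphism acts on $H$ by a scalar of large order, and this splits $H^2$ off a finite stage of the bar construction.

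In Section \ref{sec:motivic} we attach to a crystal a non-$\A^1$-invariant motivic spectrum over $\ol X$. We make it $\A^1$-invariant by a variant of the colocalization used in \cite{Mer,AHI}. A priori this gives only a lax monoidal functor, and Theorem \ref{thm:gen} reduces its remaining properties to Atiyah duality. Section \ref{sec:six} concludes the proofs.

\begin{nota}
A variety is a separated $k$-scheme of finite type. Pairs are regarded as log schemes, so a morphism $\kY\to\kX$ is a morphism $\ol Y\to\ol X$ taking $Y$ into $X$. If $Q$ is smooth over $\ol X$, then $Q_{\kX}$ is the pair $(Q,D\times_{\ol X}Q)$ and $Q_X$ is its interior. We write $\map$ for mapping spectra and $K/p$ for the cone of $p$ on $K$. In a $W$-linear category, $(K/p)/p\simeq K/p\oplus K/p[1]$. A \emph{$p$-adic equivalence} is a map which is an equivalence modulo $p$. An \emph{algebra} is always an $E_\infty$-algebra.
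\end{nota}

\section{Recollections}

\subsection{Recollections on log crystals}\label{ssec:crys}
Let $\kX$ be a pair of dimension $d$. By definition, $\Crys(\kX)$ is the limit of the categories $\Perf(T)$, where $T$ runs through the affine objects of the log crystalline sites of $\kX$ over the rings $W_m$ \cite[\S5]{Kato}. It is idempotent complete, all its objects are dualizable, and $\map(\cO,\cE)=R\Gamma_{\crys}(\kX/W,\cE)$. This complex is $p$-complete.

Locally $\kX$ lifts to a formal pair over $W$, which covers the final object of the crystalline topos. The terms of its \v Cech nerve are completed divided power polynomial algebras, so they are flat over the lift through each projection. The lift is regular. Hence truncating the value on the lift defines a bounded $t$-structure on $\Crys(\kX)$. We write $\cH^i$ for its cohomology objects and call the objects of its heart \emph{coherent crystals}.

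By \cite[Theorems 6.2 and 6.4]{Kato}, a coherent crystal is locally a coherent module on the lift with an integrable, topologically quasi-nilpotent log connection, and its cohomology is computed by the log de Rham complex. In particular, the coherent crystals killed by $p$ are the coherent $\cO_{\ol X}$-modules with an integrable quasi-nilpotent log connection. If $G$ is a coherent sheaf on $\ol X$, we write $\Fn G$ for its pullback by the absolute Frobenius $F$, with the canonical connection. The functor $\Fn$ is exact.

If $M,M'$ are coherent crystals, then $M^\vee\otimes M'$ lies in degrees $[0,d+1]$. The cohomology of a coherent crystal lies in degrees $[0,2d]$. Therefore
\begin{equation}\label{eq:ext}
\Ext^i_{\Crys(\kX)}(M,M')=0\qquad\text{for }i>3d+1.
\end{equation}

Let $f$ be proper, log smooth and saturated. Then $Rf_{\crys*}$ preserves perfect crystals, satisfies the projection formula and commutes with base change (\cite[\S7]{BO}, \cite[Theorem 6.10]{Kato}). The cohomology objects of $(Rf_{\crys*}\cO)/p$ are the relative log de Rham cohomology sheaves with their Gauss--Manin connections. In particular $h(P)$ commutes with pullback, it comes from the pair $(\ol X,\emptyset)$, and $h(P)\otimes h(P')\simeq h(P\times_{\ol X}P')$. For $Q$ smooth over $\ol X$, pullback induces
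\begin{equation}\label{eq:leray}
R\Gamma_{\crys}(Q_{\kX}/W,h(P)\otimes\cE)\simeq R\Gamma_{\crys}((P\times_{\ol X}Q)_{\kX}/W,\cE).
\end{equation}
If $A$ is an abelian scheme, then $V_A=\cH^1h(A)$ is locally free and $\cH^jh(A)=\bigwedge^jV_A$ \cite[\S2.5]{BBM}.

\subsection{Recollections on motivic spectra}\label{ssec:mot}
We use three categories of sheaves of spectra:
\begin{itemize}
\item $\SH^{S^1}(S)$, the $\A^1$-invariant Nisnevich sheaves on smooth $S$-schemes;
\item $\MS^{S^1}(S)$, the Nisnevich sheaves on smooth $S$-schemes with smooth blow-up excision;
\item $\logSH^{S^1}(k)$, the strict Nisnevich sheaves on pairs that are $(\P^n,\P^{n-1})$-invariant for all $n\geq1$.
\end{itemize}
Inverting $\T=\P^1/\infty$ for the tensor product gives $\SH(S)$, $\MS(S)$ and $\logSH(k)$ \cite{Rob,AHI,BPO2}. These are compactly generated by the twists of the representable objects $M(-)$. We need the following facts.
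\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} If $P$ is smooth and projective over $S$, then $M(P)$ is dualizable in $\MS(S)$. Its dual is the Thom spectrum of $-\Omega_{P/S}$ \cite[Theorem 1.1]{AHI}.
\item\label{M2} If $\kY$ is a projective pair, then $M(\kY)$ is dualizable in $\logSH(k)$. For empty boundary this follows from \cite[Theorem A]{Park}. The general case follows by induction on the number of smooth divisors making up the boundary. Indeed, the Gysin sequence (\cite[Theorem 7.5.4]{BPO}, \cite{BPO2}) removes one of them at the cost of a Thom space, which is a cofibre of two projective bundles over a pair with fewer boundary divisors.
\item\label{M3} Passing to the interior gives a symmetric monoidal functor $\omega_\sharp\colon\logSH(k)\to\SH(k)$. Its right adjoint satisfies $(\omega^*K)(\kY)=K(Y)$. The same holds before inverting $\T$ \cite{BPO2}.
\item\label{M4} The presheaf $C\colon\kY\mapsto R\Gamma_{\crys}(\kY/W)$ is computed by the log de Rham--Witt complexes $W_m\Lambda^\bullet$, and it is an algebra in $\logSH^{S^1}(k)$ \cite[Theorem 4.2 and Remark 4.3]{Mer}. Hence it satisfies excision for blow-ups in smooth centres transversal to the boundary \cite[Theorem 7.3.3]{BPO}.
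\item\label{M5} Let $\bE$ be an algebra in $\SH(k)$ and $\bE_X$ its pullback to a variety $X$. The categories $\Mod_{\bE_X}(\SH(X))$ carry the six operations, with base change, the projection formula, localization, $\A^1$-invariance and purity (\cite{Ay}, \cite[Theorem 2.4.50 and \S7.2]{CD}). The functors $f^*$, $f_!$ and $\otimes$ preserve compact objects. The compact objects form the thick subcategory generated by the twists of the $g_*\one$ with $g$ projective \cite[\S4.2]{CD}.
\end{enumerate}

\section{Complements on crystals}

This section proves Theorem \ref{thm:gen}. Let $\kX=(\ol X,D)$ be a pair, let $D_i$ be the components of $D$, and let $M$ be a coherent crystal killed by $p$. The kernel and the cokernel of $M(-D_i)\to M$ are $\cO_{D_i}$-modules with a log connection, so each has a residue endomorphism along $D_i$.

\begin{defn}\label{def:nil}
Let $\cN$ be the class of those $M$ for which all these residues are nilpotent. A crystal $\cE\in\Crys(\kX)$ \emph{has nilpotent residues} if $\cH^m(\cE/p)\in\cN$ for all $m$.
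\end{defn}

The next lemma is a form of logarithmic Cartier descent (compare \cite[\S5]{Katz} and \cite{Ogus}). We include the proof because $M$ may have torsion.

\begin{lemma}\label{lem:cartier}
Among coherent crystals killed by $p$, the class $\cN$ is closed under kernels, cokernels and extensions. It contains the connections without poles. Each of its objects is an iterated extension of crystals of the form $\Fn G$.
\end{lemma}

\begin{proof}
Locally, choose \'etale coordinates $t_1,\dots,t_d$ such that $D=\{t_1\cdots t_r=0\}$ and $t_{r+1},\dots,t_d$ are units. The operators $\theta_i=\nabla(t_i\partial/\partial t_i)$ commute and are $\cO^p$-linear. Quasi-nilpotence means that each $\theta_i^p-\theta_i$ is nilpotent. So $M$ is the sum of its generalized eigenspaces $M_a$ for $a\in\F_p^d$, and each $M_a$ is an exact functor of $M$.

Multiplication by $t_i$ maps $M_{a-e_i}$ to $M_a$. By definition, $M\in\cN$ if and only if this map is bijective whenever $a_i\neq0$; for $i>r$ this is automatic. The first assertion follows. If $\nabla$ has no poles, then $\theta_i$ kills $M/t_iM$. If moreover $t_im=0$, then $\theta_i(t_i\otimes m)=t_i\otimes\nabla(\partial/\partial t_i)(t_im)=0$. This proves the second assertion.

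The monomials $t^a$ with $0\leq a_i<p$ form a basis of $\cO$ over $\cO^p$. So for $M\in\cN$ the map $\cO\otimes_{\cO^p}M_0\to M$ is bijective. The $\theta_i$ are nilpotent on $M_0$. Hence the sheaf $M^\nabla$ of horizontal sections, which locally lies in $M_0$, is nonzero if $M\neq0$. It is coherent over $\cO^p\cong\cO$. Since Frobenius is flat, $\Fn M^\nabla\to M$ is injective. Its cokernel lies in $\cN$, and we conclude by noetherian induction.
\end{proof}

It follows that $\Crys^{\nil}(\kX)$ is a thick subcategory containing the crystals that come from $(\ol X,\emptyset)$. Moreover, it contains $\cE$ if and only if it contains $\cE/p$.

\begin{prop}\label{prop:MB}
Let $S=\P^n_k$, with empty boundary. Then $\Fn\cO(1)$ lies in the thick subcategory of $\Crys(S)$ generated by the $h(Y)$, where $Y$ runs through the projective abelian schemes with supersingular fibres over $S_{k'}$, with $k'/k$ finite.
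\end{prop}

\begin{proof}
Put $N=3n+2$ and choose $\lambda\in\ol\F_p^{\,\times}$ of multiplicative order greater than $N$. We may assume $\lambda\in k$. Indeed, for $k'/k$ finite, direct image along $S_{k'}\to S$ is exact. It takes $h(Y)$ to $h(Y)$, and it takes $\Fn\cO(1)$ to a nonzero sum of copies of $\Fn\cO(1)$.

\emph{Step 1: the family.} Choose a supersingular elliptic curve $E$ over $\F_p$, and an integer $m\times m$ matrix $u$ whose reduction modulo $p$ has $\lambda$ as an eigenvalue. Then $u$ acts on $E^m$. Let $\ell\subseteq\Lie(E^m_k)$ be an eigenline for $\lambda$. Put $B=(E^m)^{n+1}\times S$, with $u$ acting diagonally, and consider the line subbundle
\[
\mathfrak h=\ell\otimes\cO(-1)\subseteq\ell^{\oplus(n+1)}\otimes\cO_S\subseteq\Lie(B/S).
\]
The Frobenius kernel of $E$ is $\alpha_p$, so the bracket and the $p$-operation on $\Lie(B/S)$ vanish. Hence $\mathfrak h$ is the Lie algebra of a finite flat subgroup $H$ of the Frobenius kernel of $B$, and $H$ is stable under $u$. Let $q\colon B\to A=B/H$ be the quotient. The relative Frobenius of $B$ factors through $q$, so $A$ is projective over $S$. The endomorphism $u$ descends to $A$.

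\emph{Step 2: the Dieudonn\'e crystal.} Multiplication by $p$ on $B$ factors through $q$. So $q^*\colon V_A\to V_B$ is injective and its cokernel $\Delta$ is killed by $p$. Thus $\Delta$ is the cokernel of $H^1_{\dR}(A/S)\to H^1_{\dR}(B/S)$. The conjugate filtration gives an exact sequence of connections
\[
0\to\Fn H^1(B/S,\cO)\to H^1_{\dR}(B/S)\to\Fn\omega_B\to0,
\]
functorial in the abelian scheme, where $\omega_B=\Lie(B/S)^\vee$ \cite[\S\S5 and 7]{Katz}. The subobject is the image of pullback by the relative Frobenius, so it lies in the image of $q^*$. Therefore
\[
\Delta\cong\Fn\coker(\omega_A\to\omega_B)=\Fn\mathfrak h^\vee\cong\Fn\cO(1),
\]
and $u$ acts on $\Delta$ by $\lambda^p$. Let $\mu\in W$ be the Teichm\"uller lift of $\lambda^p$.

\emph{Step 3: the bar construction.} Let $Y_\bullet$ be the simplicial abelian scheme attached by Dold--Kan to the complex $B\to A$ in homological degrees $1$ and $0$. So $Y_i=A\times_SB^i$, and $u$ acts on $Y_\bullet$. The cosimplicial crystal $V^\bullet=\cH^1h(Y_\bullet)$ corresponds to the complex $V_A\to V_B$ in degrees $0$ and $1$, and $\cH^jh(Y_\bullet)=\bigwedge^jV^\bullet$. We claim:
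\begin{enumerate}[label=(\alph*)]
\item the normalized complex of $\bigwedge^jV^\bullet$ vanishes in degrees greater than $j$;
\item $u$ acts on the cohomology of $\bigwedge^jV^\bullet$ by $\mu^j$;
\item the only cohomology of $V^\bullet$ is $\Delta$, in degree $1$.
\end{enumerate}
Claim (c) is Step 2. The other two can be checked on the underlying modules over an affine formal lift, where all terms are finite projective.

For (a), pass to the dual simplicial module. In degree $i$ it is $\bigwedge^j(V_A^\vee\oplus(V_B^\vee)^{\oplus i})$. This is spanned by wedges that involve at most $j$ of the $i$ copies of $V_B^\vee$, and these are degenerate if $i>j$.

For (b), the complex $V_A\to V_B$ is a projective resolution of $\Delta[-1]$. So $u$ and $\mu$ are homotopic endomorphisms of it. The same holds for the dual complex, and hence for the dual simplicial module. Any functor preserves simplicial homotopies. So $\bigwedge^ju$ is homotopic to $\bigwedge^j\mu=\mu^j$.

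\emph{Step 4: splitting off $\Delta$.} Apply the $N$-th partial totalization to the truncation triangle of $h(Y_\bullet)$. We get a $u$-equivariant triangle $K'\to K\to K''$ with
\[
K'=\Tot_N\tau^{\leq N}h(Y_\bullet),\qquad K=\Tot_Nh(Y_\bullet),\qquad K''=\Tot_N\tau^{>N}h(Y_\bullet).
\]
The object $K$ lies in the thick subcategory generated by $h(Y_0),\dots,h(Y_N)$, and $K''$ lies in degrees greater than $N$. By (a), the Postnikov filtration gives a $u$-equivariant spectral sequence
\[
E_2^{i,j}=H^i({\textstyle\bigwedge^j}V^\bullet)\quad(0\leq j\leq N)\quad\Longrightarrow\quad\cH^{i+j}(K').
\]
An endomorphism of a bounded object that vanishes on cohomology is nilpotent. So by (b) there is an $e\geq1$ such that $\prod_{j=0}^N(u-\mu^j)^e=0$ in $\Hom(K',K')$.

By the choice of $\lambda$, the element $\mu^j-\mu$ is a unit of $W$ for $0\leq j\leq N$ and $j\neq1$. So there is a polynomial $\epsilon\in W[x]$ congruent to $1$ modulo $(x-\mu)^e$ and to $0$ modulo the product of the other factors $(x-\mu^j)^e$. Then $\epsilon(u)$ is an idempotent of $K'$. It acts as the identity on the row $j=1$ and as zero on the other rows. By (c), its image is $\Delta[-2]$.

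The obstruction to extending the projection $K'\to\Delta[-2]$ to $K$ lies in $\Hom(K''[-1],\Delta[-2])$. This group is built from subquotients of the groups $\Ext^{i-1}(\cH^iK'',\Delta)$ with $i>N$, which vanish by \eqref{eq:ext}. Hence $\Delta[-2]$ is a retract of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Each $h(P)$ has nilpotent residues. So if $\cE/p\in\cT(\kX)$, then $\cE/p$, and hence $\cE$, has nilpotent residues.

For the converse, let $\cT$ be the thick subcategory generated by the abelian schemes in the statement. Let $\cL$ be a very ample line bundle on $\ol X$. For $a\geq1$, the bundle $\cL^a$ is the pullback of $\cO(1)$ along a map to a projective space. The derived pullback of the crystal $\Fn\cO(1)$ is $\Fn\cL^a$, because on a lift $\Fn\cO(1)$ is locally $\cO/p$. So $\Fn\cL^a\in\cT$ by Proposition \ref{prop:MB}. Generating sections $s_0,\dots,s_n$ of $\cL$ give exact Koszul complexes
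\[
0\to\cL^a\to(\cL^{a+1})^{\oplus(n+1)}\to\dots\to\cL^{a+n+1}\to0.
\]
By descending induction, $\Fn\cL^a\in\cT$ for all $a\in\Z$.

Let $G$ be a coherent sheaf and $m=3d+1$. Choose an exact sequence
\[
0\to G'\to G_m\to\dots\to G_0\to G\to0
\]
in which each $G_i$ is a finite sum of powers of $\cL$. Applying $\Fn$ and composing the connecting maps gives a map $\Fn G\to\Fn G'[m+1]$ whose fibre lies in $\cT$. This map is zero by \eqref{eq:ext}, so $\Fn G\in\cT$. By Lemma \ref{lem:cartier}, $\cN\subseteq\cT$. If $\cE$ has nilpotent residues, then $\cE/p$ is an iterated extension of shifts of objects of $\cN$, so it lies in $\cT$.
\end{proof}

\begin{cor}\label{cor:tensor}
On projective pairs, $\Crys^{\nil}$ is stable under tensor products, duals and pullbacks.
\end{cor}

\begin{proof}
The categories $\cT(\kX)$ are stable under tensor products and pullbacks, and $(\cE\otimes\cE')/p$ is a retract of $\cE/p\otimes\cE'/p$. For duals, note that $\cE^\vee/p\simeq(\cE/p)^\vee[1]$ and that $h(P)^\vee$ comes from $(\ol X,\emptyset)$.
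\end{proof}

\section{Application to motivic sheaves}\label{sec:motivic}

\subsection{Two formal lemmas}
Let $\cS$ be one of the three categories of sheaves in \S\ref{ssec:mot}, with the adjunction $\Sigma^\infty\colon\cS\rightleftarrows\cS[\T^{-1}]\colon\Omega^\infty$. In either category, consider an algebra $A$ with a class $c\colon\T\to A[2]$. We call an $A$-module $M$ \emph{periodic} if multiplication by $c$ is an equivalence $M\to\uHom(\T,M)[2]$. We call $(A,c)$ a \emph{periodic algebra} if $A$ is periodic over itself. Maps of periodic algebras are required to preserve $c$. Periodicity is the projective bundle formula for $\P^1$; compare \cite{CDWeil,AI} for constructions of the following kind.

\begin{lemma}\label{lem:periodic}
The functor $\Omega^\infty$ is an equivalence from the periodic algebras in $\cS[\T^{-1}]$ to the periodic algebras in $\cS$. For a periodic algebra $A$ in $\cS[\T^{-1}]$, it identifies $\Mod_A$ with the category of periodic $\Omega^\infty A$-modules, which is a symmetric monoidal localization of $\Mod_{\Omega^\infty A}(\cS)$.
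\end{lemma}

\begin{proof}
Let $A_0$ be a periodic algebra in $\cS$. The periodic $A_0$-modules form the symmetric monoidal localization of $\Mod_{A_0}(\cS)$ at the map $c\colon A_0\otimes\T\to A_0[2]$. Its unit is $A_0$, and $\T$ is invertible in it. By the universal properties, it is also the localization of $\Mod_{\Sigma^\infty A_0}(\cS[\T^{-1}])$ at the same map. There the cone of $c$ is dualizable, so the local objects form a tensor ideal closed under colimits. Hence the localization is the category of modules over an algebra $A=(\Sigma^\infty A_0)[c^{-1}]$.

Comparing right adjoints, $\Omega^\infty$ identifies $A$-modules with periodic $A_0$-modules, and $\Omega^\infty A\simeq A_0$. The functor $A_0\mapsto A$ is left adjoint to $\Omega^\infty$ on periodic algebras, and we have shown that the unit is an equivalence. So is the counit, because $\Omega^\infty$ is conservative on $A$-modules.
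\end{proof}

The second lemma is a version of the colocalization argument of \cite[\S6]{AHI}. Let $L\colon\cC\to\cC'$ be a colimit-preserving symmetric monoidal functor of compactly generated stable $\infty$-categories with compact units. Assume that $L$ preserves compact objects and that its right adjoint $R$ satisfies $\one\simeq R\one$. Let $\cU\subseteq\cC$ be a thick subcategory of dualizable objects which contains $\one$ and is closed under tensor products and duals. The inclusion $\Ind\cU\subseteq\cC$ has a lax symmetric monoidal right adjoint $\Lambda$. Put $\Pi=L\Lambda\colon\cC\to\cC'$.

\begin{lemma}\label{lem:Pi}
The functor $\Pi$ is exact and lax symmetric monoidal, and it agrees with $L$ on $\cU$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item There is a lax symmetric monoidal transformation $R\Pi\to\mathrm{id}$. It induces equivalences $\map(LU,\Pi K)\simeq\map(U,K)$ for $U\in\cU$ and $K\in\cC$.
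\item The map $\Pi U\otimes\Pi K\to\Pi(U\otimes K)$ is an equivalence for $U\in\cU$ and $K\in\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection formula for dualizable objects gives $RLU\simeq U\otimes R\one\simeq U$ for $U\in\cU$. Since $R$ preserves colimits, $RL\simeq\mathrm{id}$ on $\Ind\cU$. So $R\Pi\simeq\Lambda$, which gives (a). The projection formula for $\Lambda$ gives (b).
\end{proof}

\subsection{The ring spectrum}
The following is a multiplicative form of \cite[Theorem C]{Park} and \cite[Proposition 6.27]{AHI}.

\begin{prop}\label{prop:E}
There is an oriented periodic $W$-algebra $\bE$ in $\SH(k)$, with a map of periodic algebras $\theta\colon\omega^*\Omega^\infty\bE\to C$ such that $\bE(Y)\to R\Gamma_{\crys}(\kY/W)$ is an equivalence for every projective pair $\kY$.
\end{prop}

\begin{proof}
Let $K^M_n$ be the unramified Milnor $K$-sheaves. They are strictly $\A^1$-invariant, so
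\[
\cK(Y)=\bigoplus_{n\geq0}R\Gamma_{\Nis}(Y,K_n^M)[-n]
\]
is an algebra in $\SH^{S^1}(k)$. By the projective bundle formula it is periodic for the class of $\cO(1)$ in $H^1(\P^1,K_1^M)$.

Let $\kY$ be a pair and $j\colon Y\to\ol Y$ the inclusion. By purity for the strata of the boundary, $R^ij_*K_n^M=0$ for $i>0$. The map $\dlog\colon K_n^M\to W_m\Omega^n$ takes $j_*K_n^M$ into $W_m\Lambda^n_{\kY}$. This is clear on symbols at points of codimension one, and $W_m\Lambda^n$ is unramified \cite[Theorems 3.3 and 4.2]{Mer}. We obtain maps of sheaves of commutative differential graded algebras $\bigoplus_nj_*K_n^M[-n]\to W_m\Lambda^\bullet_{\kY}$, functorial in $\kY$ and $m$. They give a map of algebras $\omega^*\cK\to C$. The image of the class of $\cO(1)$ is its crystalline Chern class $c$, for which $C$ is periodic.

Let $\bK\in\SH(k)$ and $\bH\in\logSH(k)$ be the periodic algebras corresponding to $\cK$ and $C$ under Lemma \ref{lem:periodic}. The same lemma gives maps of algebras $\omega^*\one\to\omega^*\bK\to\bH$. So $\bH$ is an algebra in $\cC=\Mod_{\omega^*\one}(\logSH(k))$.

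Apply Lemma \ref{lem:Pi} to the functor $\cC\to\SH(k)$ induced by $\omega_\sharp$, taking for $\cU$ all dualizable objects. Put $\bE=\Pi\bH$. We get a map of algebras $\omega^*\bE\to\bH$. By \ref{M2}, it is an equivalence on $M(\kY)$ for every projective pair $\kY$. In particular $\map(\one,\bE)=W$, so $\bE$ is a $W$-algebra, and $c$ lifts to $\bE$. The map $\bE\to\uHom(\T,\bE)[2]$ lies in $L(\Ind\cU)$. It is an equivalence on each $LU$ because $\bH$ is periodic, so it is an equivalence. Finally, the Chern classes of $\cO(1)$ in $H^2(\bE(\P^n))=H^2_{\crys}(\P^n/W)$ come from a class on $\P^\infty$. Under periodicity this class is an orientation.
\end{proof}

For a variety $X$, put $\cM(X)=\Mod_{\bE_X}(\SH(X))$. Since $\bE$ is periodic and oriented, twisting by a vector bundle of rank $r$ is the shift $[2r]$ on $\cM(X)$.

\subsection{From crystals to modules}
Fix a projective pair $\kX$, and let $j\colon X\to\ol X$ be the inclusion. Let $\bB=j_*\bE_X$, regarded as an algebra in $\MS(\ol X)$. It is periodic, and $\bB(Q)=\bE(Q_X)$ for $Q$ smooth over $\ol X$. Put
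\[
\cC(\kX)=\Mod_{\bB}(\MS(\ol X)).
\]
Restriction to $X$, $\A^1$-localization and extension of scalars give a symmetric monoidal functor $L\colon\cC(\kX)\to\cM(X)$ with $LM(Q)=M(Q_X)$. Its right adjoint is $j_*$, which takes $\one$ to $\one$.

Let $\cU\subseteq\cC(\kX)$ be the thick subcategory generated by the $M(P)$ with $P$ smooth and projective over $\ol X$. It is closed under tensor products. Let $\xi$ be a vector bundle of rank $r$ on $P$. The $\bE$-Thom class of $\xi|_{P_X}$ is a $\bB$-cohomology class of the Thom spectrum of $\xi$. It defines a map $\Sigma^\xi\bB|_P\to\bB|_P[2r]$ of modules over $P$. This map is an equivalence, as one checks where $\xi$ is trivial. So by \ref{M1}, the dual of $M(P)$ is $M(P)[-2r]$ if $P$ has relative dimension $r$. Hence $\cU$ consists of dualizable objects and is closed under duals. Lemma \ref{lem:Pi} now gives a functor $\Pi\colon\cC(\kX)\to\cM(X)$.

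For $\cE\in\Crys^{\nil}(\kX)$, define a presheaf on smooth $\ol X$-schemes by
\[
\Gamma(\cE)(Q)=R\Gamma_{\crys}(Q_{\kX}/W,\cE).
\]
The functor $\Gamma$ is exact and lax symmetric monoidal, and $\theta$ gives a map of algebras $\Omega^\infty\bB\to\Gamma(\cO)$. We claim that $\Gamma(\cE)$ satisfies Nisnevich excision and smooth blow-up excision, and that it is periodic. Each condition says that certain maps of $p$-complete complexes are equivalences, so it can be checked for $\cE/p$. By Theorem \ref{thm:gen} we may then take $\cE=h(P)$. In that case the conditions follow from \eqref{eq:leray} and the same properties of $C$.

By Lemma \ref{lem:periodic}, we may therefore regard $\Gamma$ as a lax symmetric monoidal functor to $\cC(\kX)$. We put
\[
\Psi=\Pi\circ\Gamma\colon\Crys^{\nil}(\kX)\longrightarrow\cM(X).
\]

\begin{thm}\label{thm:Psi}
Let $\cE,\cE'\in\Crys^{\nil}(\kX)$.
\begin{enumerate}
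\item $\map(\one,\Psi\cE)\simeq R\Gamma_{\crys}(\kX/W,\cE)$.
\item For $g\colon P\to\ol X$ smooth and projective, $\Psi h(P)\simeq M(P_X)^\vee\simeq g_*\one$. In particular $\Psi\cO\simeq\one$.
\item The object $(\Psi\cE)/p$ is compact.
\item The map $\Psi\cE\otimes\Psi\cE'\to\Psi(\cE\otimes\cE')$ is a $p$-adic equivalence.
\item For a morphism of projective pairs $f\colon\kY\to\kX$ there is a natural $p$-adic equivalence $f^*\Psi\cE\to\Psi f^*\cE$. It is compatible with composition and with the identification in (1).
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Lemma \ref{lem:Pi}(a) with $U=\one$.

(2) By \eqref{eq:leray} we have $\Gamma(h(P)\otimes\cE)\simeq\uHom(M(P),\Gamma\cE)$. For $\cE=\cO$, the unit $\one\to\Gamma\cO$ thus induces a map
\[
\eta_P\colon M(P)^\vee\longrightarrow\Gamma h(P).
\]
Evaluate it on $M(Q)$, with $Q$ smooth and projective over $\ol X$. The result is the map $\theta$ for the projective pair $(P\times_{\ol X}Q)_{\kX}$, which is an equivalence by Proposition \ref{prop:E}. So $\Lambda\eta_P$ is an equivalence, and hence so is $\Pi\eta_P$. Its source is $L(M(P)^\vee)=M(P_X)^\vee=g_*\one$.

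(3) By Theorem \ref{thm:gen} and (2), $\Psi(\cE/p)$ lies in the thick subcategory generated by the compact objects $g_*\one$.

(4) By Theorem \ref{thm:gen}, it is enough to show that the map is an equivalence when $\cE=h(P)$. The composite
\[
M(P)^\vee\otimes\Gamma\cE'\xrightarrow{\ \eta_P\otimes1\ }\Gamma h(P)\otimes\Gamma\cE'\longrightarrow\Gamma(h(P)\otimes\cE')\simeq\uHom(M(P),\Gamma\cE')
\]
is the canonical map, since \eqref{eq:leray} is induced by pullback and so is multiplicative. It is an equivalence because $M(P)$ is dualizable. By Lemma \ref{lem:Pi}(b), the composite
\[
\Pi(M(P)^\vee)\otimes\Psi\cE'\longrightarrow\Psi h(P)\otimes\Psi\cE'\longrightarrow\Psi(h(P)\otimes\cE')
\]
is then an equivalence. The first arrow is an equivalence by (2), so the second is one too.

(5) The map $\bE_X\to f_*\bE_Y$ gives a map of algebras $\bB_{\kX}\to f_*\bB_{\kY}$. Hence it gives a symmetric monoidal left adjoint $f^*\colon\cC(\kX)\to\cC(\kY)$. This functor commutes with $L$ and takes $M(Q)$ to $M(Q\times_{\ol X}\ol Y)$. So it preserves $\Ind\cU$, and we get a natural map $f^*\Pi\to\Pi f^*$ which is an equivalence on $\cU$.

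Pullback in crystalline cohomology gives a map $\Gamma\cE\to f_*\Gamma f^*\cE$. It is a map of $\bB_{\kX}$-modules because $\theta$ is natural in the pair. Its adjoint is a map $f^*\Gamma\cE\to\Gamma f^*\cE$. We obtain
\[
f^*\Pi\Gamma\cE\longrightarrow\Pi f^*\Gamma\cE\longrightarrow\Pi\Gamma f^*\cE,
\]
with the stated compatibilities. For $\cE=h(P)$, the map $f^*\Gamma\cE\to\Gamma f^*\cE$ carries $f^*\eta_P$ to $\eta_{P\times_{\ol X}\ol Y}$. By the proof of (2), the composite above is then the equivalence $f^*(M(P_X)^\vee)\simeq M(P_X\times_XY)^\vee$. The general case follows from Theorem \ref{thm:gen}.
\end{proof}

\section{The constructible integral \texorpdfstring{$p$}{p}-adic sheaves}\label{sec:six}

\begin{defn}
For a variety $X$, let $\cD(X)\subseteq\cM(X)$ be the full subcategory of $p$-complete objects. Let $\cD^c(X)\subseteq\cD(X)$ consist of those $K$ such that $K/p$ is compact in $\cM(X)$. We put $R\Gamma(X,K)=\map(\one,K)$ and $R\Gamma_c(X,K)=R\Gamma(\Spec k,a_!K)$. For a projective pair $\kX$ and $\cE\in\Crys^{\nil}(\kX)$, we let $\Phi\cE$ be the $p$-completion of $\Psi\cE$.
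\end{defn}

The functors $f_*$, $f^!$ and $\uHom$ preserve $p$-complete objects. We define $f^*$, $f_!$ and $\otimes$ on $\cD$ by completing the corresponding functors on $\cM$. All six are exact, so modulo $p$ they agree with the operations on $\cM$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
A map in $\cD(X)$ is an equivalence if it is one modulo $p$. So the formulas in (1) follow from \ref{M5} and the triviality of twists. The functors $f^*$ and $f_!$ preserve $\cD^c$ by \ref{M5}. So does $\otimes$, since $(K\otimes K')/p$ is a retract of $K/p\otimes K'/p$.

By Theorem \ref{thm:Psi}, the functor $\Phi$ lands in $\cD^c(X)$, is symmetric monoidal and commutes with pullback. Moreover, $R\Gamma(X,\Phi\cE)$ is the completion of $\map(\one,\Psi\cE)=R\Gamma_{\crys}(\kX/W,\cE)$, which is already complete. By Corollary \ref{cor:tensor}, every object of $\Crys^{\nil}(\kX)$ has a dual in that category. Hence
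\[
\map(\Phi\cE,\Phi\cE')\simeq R\Gamma(X,\Phi(\cE^\vee\otimes\cE'))\simeq R\Gamma_{\crys}(\kX/W,\cE^\vee\otimes\cE')\simeq\map(\cE,\cE'),
\]
so $\Phi$ is fully faithful.
\end{proof}

\subsection{Under resolution of singularities}

\begin{nota}\label{nota:RS}
The field $k$ \emph{admits resolution of singularities} if the following holds. Let $Y$ be a reduced variety and $Z\subseteq Y$ a nowhere dense closed subset containing the singular locus. Then there is a projective morphism $\pi\colon Y'\to Y$, an isomorphism over $Y-Z$, such that $Y'$ is smooth and $\pi^{-1}(Z)$ is the support of a strict normal crossing divisor.
\end{nota}

We assume this in the two proofs below. The argument for part (1) is Ayoub's \cite[\S\S2.2--2.3]{Ay}, which we recall.

\begin{proof}[Proof of Theorem \ref{thm:RS}, (1) and (2)]
By \ref{M5}, the compact objects of $\cM(X)$ are generated by the $g_*\one$ with $g\colon Y\to X$ projective. Using the triangle of an abstract blow-up and induction on $\dim Y$, we may take $Y$ smooth.

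Let $f\colon X\to X'$ be a morphism. By Nagata's theorem and resolution, $fg=\ol g\circ j$, where $\ol g$ is proper and $j$ is the inclusion of the interior of a pair. By localization and purity, $j_*\one$ is an iterated extension of shifted direct images of $\one$ from the closed strata. So $f_*g_*\one=\ol g_*j_*\one$ is compact.

Next, $\DD g_*\one\simeq g_*\DD\one\simeq g_*\one[2\dim Y]$ for $Y$ connected. So $\DD$ preserves compact objects, and $K\to\DD\DD K$ is an equivalence for them. For compact objects we then have $f^!\simeq\DD f^*\DD$ and $\uHom(K,K')\simeq\DD(K\otimes\DD K')$. Thus all six operations preserve compact objects of $\cM$. Reducing modulo $p$ gives (1); for $\uHom$, note that $\uHom(K,K')/p$ is a retract of $\uHom(K/p,K'/p)[1]$.

For $X=\Spec k$ we have $\Crys(X)=\Perf(W)$, which is generated by $\cO$. By Theorem \ref{thm:Psi}(2), $g_*\one\simeq\Psi h(Y)$ lies in the thick subcategory generated by $\one$ whenever $Y$ is smooth and projective. So $\one$ is a compact generator of $\cM(\Spec k)$, with endomorphism ring $W$. Hence $\cM(\Spec k)$ is the derived category of $W$. A $p$-complete complex with perfect reduction is perfect, and (2) follows.
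\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RS}, (3)]
Let $f\colon\kY\to\kX$ be log smooth and saturated, and let $\cF\in\Crys^{\nil}(\kY)$. We first check that $Rf_{\crys*}\cF$ has nilpotent residues. By Theorem \ref{thm:gen} we may take $\cF=h(P)$. Replacing $\kY$ by $P_{\kY}$, we may take $\cF=\cO$.

A saturated morphism is of Cartier type \cite{Tsuji}. So by the log Cartier isomorphism \cite[Theorem 4.12]{Kato}, the conjugate spectral sequence reads
\[
E_2^{a,b}=F^*R^af_*\Omega^b_{\kY/\kX}\ \Longrightarrow\ \cH^{a+b}((Rf_{\crys*}\cO)/p).
\]
It is compatible with the Gauss--Manin connections. The connection on $E_2$ is the canonical one, because the forms $y^p\dlog y_1\wedge\dots\wedge\dlog y_b$ representing the inverse Cartier operator lift to closed absolute forms. By Lemma \ref{lem:cartier}, the abutment lies in $\cN$.

Now let $\alpha\colon\Phi Rf_{\crys*}\cF\to f_*\Phi\cF$ be adjoint to
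\[
f^*\Phi Rf_{\crys*}\cF\simeq\Phi f^*Rf_{\crys*}\cF\longrightarrow\Phi\cF.
\]
It suffices to show that $\alpha$ is an equivalence on sections over each affine $Z$ smooth over $X$. By resolution, $Z$ is the interior of a projective pair $\kZ$ over $\kX$. The log scheme $\kV=\kZ\times_{\kX}\kY$ is projective, fs and log smooth over $k$, and its trivial locus is $Z\times_XY$. There is a log blow-up $\pi\colon\kV'\to\kV$ such that $\kV'$ is a projective pair \cite[Theorem 5.10]{Niz}. By Theorem \ref{thm:main}(2), the map induced by $\alpha$ on sections over $Z$ is the composite
\[
R\Gamma_{\crys}(\kZ/W,Rf_{\crys*}\cF)\longrightarrow R\Gamma_{\crys}(\kV/W,\cF)\longrightarrow R\Gamma_{\crys}(\kV'/W,\cF).
\]
The first arrow is an equivalence by base change. For the second, reduce modulo $p$ and filter the log de Rham complexes by degree. Since $\pi$ is log \'etale, $\Omega^i_{\kV'}=\pi^*\Omega^i_{\kV}$. Moreover $R\pi_*\cO=\cO$ \cite[Theorem 11.3]{KatoToric}. So the second arrow is an equivalence on graded pieces, by the projection formula.
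\end{proof}

\begin{remark}
Let $\cE$ be a locally free log $F$-crystal on a projective pair $\kX$. Its residues are nilpotent. By Shiho's comparison theorems \cite[Theorems 2.4.4 and 3.1.1]{Shiho}, $R\Gamma(X,\Phi\cE)[1/p]$ is the rigid cohomology of $X$ with coefficients in the associated overconvergent $F$-isocrystal. We do not construct a $t$-structure on $\cD^c(X)$, nor do we compare $\cD^c(X)[1/p]$ with arithmetic $\cD$-modules.
\end{remark}

\begin{remark}
The analogy with $\Z_\ell$-sheaves has two unavoidable limits. The first is the failure of finite \'etale descent \cite{AC}. The second is that stalks at closed points do not detect zero objects. Let $g\colon\mathbf G_m\to\mathbf G_m$ be the map $t\mapsto t^p$, and let $K$ be the cone of $\one\to g_*\one$. By proper base change and localization, all stalks of $K$ at closed points vanish. But $g^*$ is multiplication by $p$ on $H^1(\mathbf G_m,\one)=W$, so $K\neq0$. The same argument applies to any formalism with base change and localization that satisfies \ref{iii}.
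\end{remark}

\end{document}
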